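\documentclass[11pt,a4paper]{amsart}
\title{Periodicity for modules over commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate,fullpage,hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\one}{\mathds{1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Sym}{Sym}
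\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\begin{abstract}
We extend the Hopkins-Smith periodicity theorem from the sphere to an arbitrary commutative ring spectrum. If $M$ and $N$ are perfect modules and $M$ is torsion, then either $M$ lies in the thick subcategory generated by $N$, or $M$ has a central, non-nilpotent self-map which vanishes after tensoring with $N$. Moreover, every thick subcategory of torsion perfect modules is generated by generalized Moore modules. No finiteness hypothesis is placed on the ring. A weaker periodicity theorem holds for all perfect modules, and a commutative rational DGA shows that the stronger one does not.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The modules over a commutative ring spectrum form a category which looks much like the derived category of a ring, and one would like to know how much commutative algebra is valid there. Over the rationals there is a direct comparison. Shipley's algebraicization theorem~\cite{Shipley} replaces a commutative $H\Q$-algebra by a commutative DGA, and Williamson~\cite{Williamson} showed that this identifies the module categories together with their tensor products. In other characteristics commutative DGAs are not available as models, and a theorem of algebra must often be reformulated before it can be true for spectra.

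One such theorem says that perfect complexes are controlled by ring elements. By work of Hopkins, Neeman and Thomason~\cite{Hopkins,Neeman,Thomason}, every thick subcategory of perfect complexes over a commutative ring is generated by Koszul complexes. A ring spectrum need not have enough elements for this, since over the sphere every element of positive degree is nilpotent. The periodicity theorem of Hopkins-Smith~\cite{HS} finds the missing elements $v_1,v_2,\ldots$ as self-maps of torsion modules, and the generalized Moore spectra which they define take the place of Koszul complexes. We show that this is what happens over every commutative ring spectrum.

Let $A$ be a commutative ring spectrum. A perfect $A$-module $M$ is \emph{torsion} if its identity map has finite order. Following Sanders~\cite{Sanders}, we call a self-map $v\colon\Sigma^dM\to M$ of even degree \emph{balanced} if $v\otimes1=1\otimes v$ on $M\otimes_AM$. Such a map commutes with every self-map of $M$. We have three main results, all of which are proved in Section~\ref{sec:main}. The first is the periodicity theorem.

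\begin{thm}\label{thm:A}
Let $A$ be a commutative ring spectrum and let $M$ and $N$ be perfect $A$-modules with $M$ torsion. The following are equivalent:
\begin{enumerate}[(i)]
\item $M$ does not lie in the thick subcategory generated by $N$;
\item $M$ has a balanced self-map $v$ which is not nilpotent and satisfies $v\otimes_AN=0$.
\end{enumerate}
\end{thm}

If $A$ is the $p$-local sphere, $M$ has type $n\geq1$ and $N$ has type $n+1$, then $v$ is a $v_n$-self-map. A \emph{generalized Moore module} is a module $A/(v_0,\ldots,v_n)$ obtained from $A$ by repeatedly taking the cone of a balanced self-map. Our second result says that there are always enough of these.

\begin{thm}\label{thm:B}
Let $A$ be a commutative ring spectrum. Every thick subcategory consisting of torsion perfect $A$-modules is generated by the generalized Moore modules which it contains.
\end{thm}

Thirdly, we determine what is left when the torsion hypothesis is removed.

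\begin{thm}\label{thm:C}
Let $A$ be a commutative ring spectrum and let $M$ and $N$ be perfect $A$-modules with $M\notin\thick(N)$. There is a perfect module $W$ with $\thick(W)=\thick(M)$, and a non-nilpotent self-map $v$ of $W$ of even degree, such that $v\otimes1-1\otimes v$ is nilpotent on $W\otimes_AW$ and $v\otimes_AN=0$.
\end{thm}

One cannot always take $W=M$, even for $M=A$. Example~\ref{eg:rational} shows this with a commutative rational DGA on three generators. Thus periodicity takes its weaker form in the setting where algebraic models exist. The same example shows that the following consequence of Theorem~\ref{thm:A} fails rationally.

\begin{cor}\label{cor:D}
Let $A$ be a commutative ring spectrum in which some positive integer is zero.
\begin{enumerate}[(i)]
\item A perfect module $N$ generates all perfect modules if and only if every homogeneous element of $\pi_*A$ which annihilates the identity of $N$ is nilpotent.
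\item An $A$-algebra $B$ which is perfect as a module is descendable in the sense of~\cite{MathewGalois} if and only if every homogeneous element in the kernel of $\pi_*A\to\pi_*B$ is nilpotent.
\end{enumerate}
\end{cor}

\subsection*{Motivation and related work}
Thick subcategories are classified by the Balmer spectrum~\cite{Balmer05}, and the usual way to study it is to compare it with the spectrum of $\pi_*A$. The two agree when $\pi_*A$ is even and regular, by Dell'Ambrogio-Stanley~\cite{DS}, and when $A$ is rational with Noetherian homotopy, by Mathew~\cite{Mathew}. To deal with cases such as the sphere, Sanders~\cite{Sanders} proposed studying the fibres of the comparison map through balanced self-maps, and iterating. By Theorem~\ref{thm:B}, any two points of positive characteristic are separated by the support of a generalized Moore module. In this sense the iteration always succeeds for commutative ring spectra.

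Periodicity theorems are known in several particular settings beyond~\cite{HS}. Burklund-Hausmann-Levy-Meier~\cite{BHLM} prove one for compact $G$-spectra with $G$ finite, and use it to compute the Balmer spectrum. Randal-Williams~\cite{RW} constructs periodic self-maps over graded $E_2$-algebras in positive characteristic, under connectivity hypotheses. There is also an analogue in algebraic geometry: Ito-Olander~\cite{IO} show that a line bundle whose powers generate the derived category has many sections, in positive or negative powers, on every subvariety. We are not aware of an earlier periodicity theorem for arbitrary commutative ring spectra. Our results assert existence and give no bound on the degree of $v$. The proof uses the theorems of~\cite{DHS,HS}, so it is not a new proof of them.

The main difficulty is the lack of residue fields. At finite height they are supplied by the chromatic Nullstellensatz of Burklund-Schlank-Yuan~\cite{BSY}. Over $\F_p$ with $p$ odd, Riedel~\cite{Riedel} has shown that they need not exist. We work instead with the homological residue fields of Balmer-Krause-Stevenson~\cite{BKS}. The central construction, Theorem~\ref{thm:realize}, starts from a scalar which is only defined point by point. It produces a module supported on the graph of this scalar in a projective line, on which the coordinate of the line acts as the required self-map.

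Several ideas are borrowed. The use of idempotents in the group rings of symmetric groups is due to Jeff Smith, see~\cite{HS}, and Schur functors are used in rational tensor triangular geometry by Hyslop~\cite{Hyslop}. Lemma~\ref{lem:transfer} is the thick subcategory argument of~\cite{HS}, and Lemma~\ref{lem:origin} is modelled on~\cite{DHS}. Simplifying a ring by attaching commutative cells is the method of~\cite{Mathew,BSY,Riedel}. Like Barthel-Hyslop-Ramzi~\cite{BHR}, we use $E_m$-algebras where commutative ones do not exist, and we obtain them from Burklund's work~\cite{Burklund}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the facts about homological residue fields which we need. Section~\ref{sec:functions} develops the formal properties of self-maps, and Section~\ref{sec:realize} gives the method for constructing them. Points of finite and infinite height are treated in Sections~\ref{sec:finite} and~\ref{sec:infinite} respectively. We prove the main theorems in Section~\ref{sec:main}, and end with the rational example in Section~\ref{sec:rational}.

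\subsection*{Conventions}
A commutative ring spectrum is an $E_\infty$-ring. A \emph{ring} $\Lambda$ is an $E_m$-ring spectrum for some $m\geq4$, and ring maps are at least $E_4$. The homotopy category of $\Lambda$-modules is then a rigidly-compactly generated tensor triangulated category, whose unit and product we write as $\one$ and $\otimes$. Every thick subcategory of perfect modules is an ideal. We write $M^*$ for the dual of $M$ and $M/v$ for the cone of a self-map. We identify fields with their Eilenberg-MacLane spectra, and often suppress base change from the notation.

\section{Tensor triangular preliminaries}\label{sec:prelim}
In this section we set out the background on ring spectra and their points.

\subsection{Localizations and quotients}
For a perfect module $K$ we write $L_K\Lambda$ for the finite localization of $\Lambda$ which kills $K$. Finite localizations preserve $E_m$-algebra structures, and in particular so does inverting homogeneous elements. We will use two consequences of Thomason's theorem on dense subcategories~\cite{Thomason}. If $M$ is perfect then $M\oplus\Sigma M$ is a finite cell module, and if $M$ is perfect over a finite localization of $\Lambda$ then $M\oplus\Sigma M$ is extended from a perfect $\Lambda$-module.

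\begin{thm}[{\cite[1.4, 1.5]{Burklund}}]\label{thm:burklund}
Let $\xi\colon I\to\one$ be a map in a stably $E_m$-monoidal $\infty$-category with $m\geq2$, and suppose that $\cone(\xi)$ has a right unital multiplication. Then $\cone(\xi^{\otimes q})$ admits an $E_n$-algebra structure whenever $n\leq m$ and $q>n$. The hypothesis holds for the square of an element of even degree in the homotopy of a ring.
\end{thm}

\subsection{Points}
A \emph{point} of $\Lambda$ is a homological prime, that is, a maximal Serre $\otimes$-ideal in the category of finitely presented additive presheaves on perfect $\Lambda$-modules. Write $X(\Lambda)$ for the set of points. Each point $x$ determines a Gabriel quotient $\cA_x$ of the category of all additive presheaves, and a functor $h_x$ from $\Lambda$-modules to $\cA_x$. We say that a module or map has a property \emph{at $x$} if its image under $h_x$ does. For a perfect module $M$, let $\supp M$ be the set of points at which it is non-zero.

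\begin{prop}[{\cite{Balmer05,BKS,BalmerNil,BalmerBig}}]\label{prop:points}\leavevmode
\begin{enumerate}[(i)]
\item The category $\cA_x$ is a non-zero locally coherent Grothendieck category, with a tensor product which preserves colimits. The functor $h_x$ is homological and symmetric monoidal, and preserves filtered colimits. Its values are flat, and are finitely presented on perfect modules. Every finitely presented subobject of $\one$ is the image of $h_x(\xi)$ for some $\xi\colon Y\to\one$ with $Y$ perfect.
\item In $\cA_x$, the tensor product of a non-zero flat object and a non-zero finitely presented object is non-zero.
\item We have $M\in\thick(N)$ if and only if $\supp M\subseteq\supp N$. A family of finite Boolean combinations of supports which has empty intersection has a finite subfamily with empty intersection.
\item A map with perfect source which is zero at every point is $\otimes$-nilpotent.
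\item For each point $x$ there is a module $E_x\neq0$ such that $\xi\otimes E_x=0$ for every map $\xi$ of perfect modules which is zero at $x$. For each module $E\neq0$ there is a point at which all maps $\xi$ of perfect modules with $\xi\otimes E=0$ are zero.
\item A ring map $\Lambda\to\Lambda'$ induces a map $X(\Lambda')\to X(\Lambda)$, whose image is the set of points at which $\Lambda'$ is non-zero. If $x'$ lies over $x$, then base change induces an exact symmetric monoidal functor $\cA_x\to\cA_{x'}$ which kills no non-zero finitely presented object.
\end{enumerate}
\end{prop}

Part (iv) is~\cite[4.7]{BalmerNil}, and part (vi) is in~\cite[\S\S4--5]{BalmerBig}. Part (ii) and the second half of (v) hold because the finitely presented objects killed by a non-zero flat object form a proper Serre $\otimes$-ideal. We refer to the second half of (iii) as \emph{compactness}.

\begin{lem}\label{lem:basic}\leavevmode
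\begin{enumerate}[(i)]
\item If a ring object is non-zero at $x$, then its unit is a monomorphism at $x$.
\item If a map $\xi\colon Y\to\one$ of perfect modules is non-zero at $x$, then $\one\to\cone(\xi)$ is $\otimes$-nilpotent at $x$.
\item If $x\neq y$, then some map $\one\to C$ of perfect modules is zero at $x$ and a monomorphism at $y$.
\item A homogeneous element in the homotopy of a ring object is nilpotent if it is so at every point. The same holds for a self-map of a perfect module.
\item If $W$ is perfect and a map $g\colon\Sigma^d\one\to C$ of perfect modules is $\otimes$-nilpotent at every point of $\supp W$, then $g^{\otimes j}\otimes W=0$ for some $j$.
\item Let $F\in\cA_x$ be flat and finitely presented, and let $v$ be a self-map of even degree with $v\otimes1-1\otimes v$ nilpotent on $F\otimes F$. Then $v$ is nilpotent or invertible. In particular every homogeneous endomorphism of $\one\in\cA_x$ is nilpotent or invertible.
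\end{enumerate}
\end{lem}
\begin{proof}
If $J\subseteq\one$ is non-zero and finitely presented and $F$ is non-zero and flat, then $J\otimes F\to F$ is a non-zero monomorphism. For (i), a subobject $J$ of the kernel of the unit acts as zero on the ring, so it vanishes. For (ii), the image of $h_x(\xi)$ acts as zero on $F=\colim_jh_x(\cone\xi)^{\otimes j}$. Hence $F=0$, and the claim follows since $\one$ is finitely presented.

For (iii), maximality and rigidity give a map $\xi\colon Y\to\one$ which is zero at $y$ but not at $x$. By (ii), a tensor power of $\one\to\cone(\xi)$ is as required.

For (iv), let $\alpha\in\pi_*E$ be the element. The telescope $\alpha^{-1}E$ is zero at every point, so $\one\to\alpha^{-1}E$ is $\otimes$-nilpotent. Thus $(\alpha^i)^{\otimes j}=0$ for some $i$ and $j$, and so $\alpha^{ij}=0$. For (v), the same argument applied to $W\to W\otimes\colim_j(\Sigma^{-d}C)^{\otimes j}$ gives $g^{\otimes j}\otimes W^{\otimes i}=0$ for some $i$ and $j$. Now $W$ is a retract of $W^{\otimes i}\otimes(W^*)^{\otimes(i-1)}$.

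For (vi), let $J$ be the kernel or cokernel of $v$. On $v^{-1}F\otimes J$ the map $v\otimes1$ is both invertible and nilpotent, so this object is zero. Hence $v^{-1}F=0$, or else the kernel and cokernel both vanish. For the last claim, take $F=\one$ and square the endomorphism.
\end{proof}

\begin{defn}
A ring map $\Lambda\to\Lambda'$ is a \emph{cover} if $X(\Lambda')\to X(\Lambda)$ is surjective. A ring $\Lambda$ is \emph{primary} if it is non-zero and every homogeneous element of $\pi_*\Lambda$ is nilpotent or invertible.
\end{defn}

A map which is faithfully flat on homotopy is a cover, since its unit is a monomorphism of presheaves. The localization of a ring at a minimal homogeneous prime is primary.

\subsection{Heights}
By Lemma~\ref{lem:basic}(vi), at each point either one prime $p$ is nilpotent or all primes are invertible, so points have a characteristic. The points of the $p$-local sphere are given by the Morava $K$-theories $K(n)$ for $0\leq n\leq\infty$, where $K(\infty)=\F_p$, see~\cite[\S5]{BalmerNil}. The \emph{height} of a point of $\Lambda$ is that of the underlying point of the sphere.

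We use the following form of the chromatic Nullstellensatz~\cite[Theorems C and 5.1]{BSY}. Let $R$ be a $T(n)$-local commutative ring spectrum. A map of compact $T(n)$-local $R$-modules is $\otimes$-nilpotent if it becomes so along every map from $R$ to a Lubin-Tate theory $E(L)$ of an algebraically closed field $L$. For $n=0$, the theory $E(L)$ is the $2$-periodic form of $L$.

\begin{prop}\label{prop:simple}
If $x$ is a point of finite height of a commutative ring spectrum $A$, then $\one$ is a simple object of $\cA_x$.
\end{prop}
\begin{proof}
We may assume that $A$ is $p$-local. Let $n$ be the height. If $\one$ is not simple, there is a cofibre sequence $Y\xrightarrow{\xi}\one\xrightarrow{g}C$ of perfect modules with both $\xi$ and $g$ non-zero at $x$. For $\zeta=\xi$ or $g^*$, let $\zeta'$ be the map to $\one$ from the fibre of $\one\to\cone(\zeta)^{\otimes j}$. By Lemma~\ref{lem:basic}(ii), we can choose $j$ so that $\gamma=\xi'\otimes(g^*)'$ is an epimorphism at $x$.

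Given a map $A\to E(L)$, let $K(L)$ be a residue field of $E(L)$. Since $K(L)$ is a field, it kills one of $\xi$ and $g$, and hence it kills $\gamma$. Let $F$ be a finite spectrum of type $n$. As $F\otimes E(L)\in\thick(K(L))$, the map $\gamma\otimes F$ becomes $\otimes$-nilpotent over $E(L)$. By the Nullstellensatz it is $\otimes$-nilpotent $T(n)$-locally. Therefore a tensor power of $\gamma$ is killed by the $v_n$-telescope of a finite spectrum of type $n$. This telescope is non-zero at $x$, which is a contradiction.
\end{proof}

\section{Self-maps as functions}\label{sec:functions}
In this section we show that suitable self-maps behave like functions on their supports.

\begin{defn}
A \emph{function} $(W,v)$ is a perfect module $W$ together with a self-map $v$ of even degree such that $v\otimes1-1\otimes v$ is nilpotent on $W\otimes W$. We write $D(v)=\supp W\setminus\supp W/v$.
\end{defn}

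The defining condition can be checked at points, by Lemma~\ref{lem:basic}(iv). By Lemma~\ref{lem:basic}(vi), $v$ is invertible at the points of $D(v)$ and nilpotent at all other points, where we say that it \emph{vanishes}. Powers and tensor products of functions are functions, and $D(v\otimes v')=D(v)\cap D(v')$.

\begin{defn}
A subset $Z\subseteq X(\Lambda)$ is \emph{closed} if it is an intersection of supports. A \emph{function on $Z$} is a function $(W,v)$ with $Z\subseteq\supp W$. A point $x\in Z$ is \emph{generic in $Z$} if every function on $Z$ which vanishes at $x$ vanishes at all points of $Z$.
\end{defn}

\begin{lem}\label{lem:transfer}
Let $(W,v)$ be a function and let $M\in\thick(W)$ be killed by a power of $p$. Then $M$ has a balanced self-map $w$ with $D(w)=D(v)\cap\supp M$, whose degree is a positive multiple of that of $v$.
\end{lem}
\begin{proof}
Replacing $W$ by $W\otimes M$, we may assume that $p$ is nilpotent on $W$. By Proposition~\ref{prop:points}(ii) and Lemma~\ref{lem:basic}(iv), a self-map of an object of $\thick(W)$ is nilpotent if it is so after tensoring with $W$.

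Call a self-map $w$ of $M\in\thick(W)$ \emph{compatible} if $w\otimes1-1\otimes v^q$ is nilpotent on $M\otimes W$ for some $q\geq1$. Powers of compatible maps are compatible. So are their duals, since the additive isomorphism between the endomorphisms of $M\otimes W$ and of $M^*\otimes W$ sends $w^i\otimes v^j$ to $(w^*)^i\otimes v^j$.

Let $w$ and $w'$ be compatible self-maps of $M$ and $M'$, with the same $q$. The commuting self-maps $w^*\otimes1$ and $1\otimes w'$ of $M^*\otimes M'$ have nilpotent difference, so their $p^j$th powers agree for large $j$. These powers of $w$ and $w'$ therefore commute with every map $M\to M'$. They induce a self-map of its cone, and this is compatible because an endomorphism of a triangle which is nilpotent on two vertices is nilpotent on the third. Applying the same commutation to idempotents handles retracts. Hence the objects with a compatible self-map form a thick subcategory, which contains $W$.

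If $w$ is compatible then $w\otimes1-1\otimes w$ is nilpotent, so $w^{p^j}$ is balanced for large $j$. At a point of $\supp M$, compatibility shows that $w$ is nilpotent exactly when $v$ is.
\end{proof}

\begin{cor}\label{cor:constant}
If $\Lambda$ is primary and $p$ is nilpotent in $\Lambda$, then every function on $X(\Lambda)$ vanishes everywhere or nowhere.
\end{cor}
\begin{proof}
Take $M=\one$ in Lemma~\ref{lem:transfer}.
\end{proof}

We also need to clear denominators.

\begin{lem}\label{lem:denominators}
Let $(W,v)$ be a function and put $L=L_{W/v}\Lambda$. Let $(W',t)$ be a function over $L$ with the same support as $L\otimes W$. There is a function $(W'',v'')$ over $\Lambda$ such that $\supp W''=\supp W$, $D(v'')\subseteq D(v)$, and $D(t)$ is the preimage of $D(v'')$.
\end{lem}
\begin{proof}
After adding a suspended copy of $(W',t)$, we have $W'=L\otimes W_0$ with $W_0$ perfect. The map $v\otimes1$ is invertible on $W\otimes v^{-1}W$, so $W/v\otimes v^{-1}W=0$. The fibre of $W\to v^{-1}W$ is built from $W/v$, and hence $L\otimes W=v^{-1}W$. It follows that for some $j$, the map $v^j\otimes t$ is extended from a self-map $t_0$ of $W\otimes W_0$. Put
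\[W''=\big((W\otimes W_0)\oplus W/v\big)\otimes W,\qquad v''=(t_0\oplus0)\otimes v.\]
This map is nilpotent at the points outside $D(v)$, and becomes $v^j\otimes t\otimes v$ over $L$. The claims follow by checking at points.
\end{proof}

\section{Constructing self-maps}\label{sec:realize}
In this section we turn scalars which are defined at points into functions. We say that a perfect module $V$ has \emph{rank $(a|b)$ at $x$} if $h_x(V)$ has a finite filtration whose quotients are $a$ even and $b$ odd suspensions of $\one$.

\begin{hyp}\label{hyp:ring}
The ring $\Lambda$ satisfies one of the following conditions:
\begin{enumerate}[(a)]
\item $\Lambda$ is a rational commutative ring spectrum;
\item $p$ is nilpotent in $\Lambda$, and $\pi_*\Lambda$ has a unit of positive degree;
\item $p$ is nilpotent in $\Lambda$, and $\Lambda\to\Lambda\otimes\F_p$ is a cover.
\end{enumerate}
\end{hyp}

\begin{thm}\label{thm:realize}
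Suppose that $\Lambda$ satisfies Hypothesis~\ref{hyp:ring}. Let $K$ be a perfect module, let $u\colon\one\to C$ and $f\colon\Sigma^d\one\to C$ be maps of perfect modules, and let $a,b\geq0$. Suppose that at every $x\in\supp K$, the map $u$ is a monomorphism, $\cone(u)$ has rank $(a|b)$, and
\[h_x(f)=h_x(u)\circ\phi_x\]
for some $\phi_x\colon\Sigma^d\one\to\one$ in $\cA_x$. Then there is a function $(W,t)$ such that $\supp W=\supp K$ and $D(t)$ is the set of points of $\supp K$ at which $\phi_x$ is invertible.
\end{thm}

Case (c) uses a polynomial ring over the sphere on a generator of non-zero degree. The following amount of commutativity will be enough.

\begin{lem}\label{lem:polynomial}
Let $d$ be divisible by $4$. There is a weight-graded $E_2$-ring $R$, free as an $E_1$-ring on a class $t$ of degree $d$ and weight $1$, whose multiplications $\mu_n\colon R^{\otimes n}\to R$ satisfy $\mu_n\sigma\simeq\mu_n$ as maps of graded $E_1$-rings for every $\sigma\in\Sigma_n$.
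\end{lem}
\begin{proof}
Looping $\mathbb{C}P^\infty\to BU$ twice gives an $E_2$-map $\Z\to\Z\times BU$. Taking Thom spectra gives a graded $E_2$-ring $R'$ which is free as an $E_1$-ring on a class $r$ of degree $d/2$, see~\cite[\S3.4]{Lurie}. Let $R$ be its part of even weight, regraded so that $t=r^2$ has weight $1$. By associativity it suffices to treat $n=2$.

The $E_1$-ring $R'\otimes R'$ is obtained from the free $E_1$-ring on $r_1$ and $r_2$ by attaching one cell along $r_1r_2-r_2r_1$, as one checks on integral homology. Two graded maps to $R'$ which send both $r_i$ to $r$ therefore differ by an element $\delta$ of the stable stem $\pi_1=\Z/2$. The homotopy commuting $r_1^2$ with $r_2^2$ is composed of four copies of the homotopy commuting $r_1$ with $r_2$. Hence the restrictions of the two maps to $R\otimes R$ differ by $4\delta=0$. Apply this to the multiplication of $R'$ and its composite with the swap.
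\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Replacing $(C,u,f)$ by a tensor power preserves the hypotheses, with new values of $a$ and $b$, and replaces $\phi_x$ by a power. We may therefore assume that $4$ divides $d$. In case (b) we may multiply by a unit as well, and assume that $d=0$. Call the resulting triple $(C_0,u_0,f_0)$, with degree $d_0$ and scalars $\phi_0$. Finally, let $(C,u,f)$ be its $q$th tensor power, where $q=1$ in case (a), and otherwise $q$ is a power of $p$ which is zero in $\Lambda$. Put $V=\cone(u)$.

\emph{Step 1: an idempotent.}
In case (a), let $p$ be any prime. The hook lengths of the partition
\[\lambda=\big((p-1)l,\ (p-1)(l-1),\ \ldots,\ p-1\big)\]
are prime to $p$, so its normalized Young symmetrizer is an idempotent $e\in\Z_{(p)}[\Sigma_n]$, where $n=|\lambda|$. It kills the $n$th tensor power of a super vector space of dimension $(a|b)$ over $\Q$ exactly when $\lambda$ contains the box $(a+1,b+1)$, see~\cite[1.9]{Deligne}. The same then holds for free super modules over $\Z_{(p)}$. By flatness, a filtration of an object of rank $(a|b)$ induces an equivariant filtration of its $n$th tensor power, so the same criterion applies to such objects.

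Choose $l$ so that $\lambda$ contains $(a+1,b+1)$. After adding copies of $\one\oplus\Sigma\one$ to $C$, we may assume that it contains $(a+1,b+1)$ but not $(a+2,b+2)$. Thus $K\otimes eV^{\otimes n}=0$, whereas $eU^{\otimes n}$ is non-zero at any point where $U$ has rank $(a+1|b+1)$.

In Steps 2 to 4 we assume that $d=0$, or that $\Lambda$ is an algebra over $\Q$ or $\F_p$. Then $\Lambda[t]$ and $\Lambda[s,t]$ are rings, where $|s|=0$ and $|t|=d$. We grade $\Lambda[s,t]$ by giving $s$ and $t$ weight $1$.

\emph{Step 2: the module $W$.}
Consider the perfect graded $\Lambda[s,t]$-modules
\[\cN=\cone(sf-tu)\qquad\text{and}\qquad\cW=K\otimes e\cN^{\otimes n}.\]
Each weight $\cW_j$ is a perfect $\Lambda$-module. For large $j$, the weight $j$ part of $\cW/s$ is a suspension of $K\otimes eV^{\otimes n}=0$. Hence $s\colon\cW_j\to\cW_{j+1}$ is an equivalence for large $j$, and $W=\colim_j\cW_j$ is perfect over $\Lambda$. It is obtained by setting $s=1$, so it underlies the $\Lambda[t]$-module $K\otimes e\cone(g)^{\otimes n}$, where $g=f-tu$. In particular it has a self-map $t$, and $\supp W\subseteq\supp K$.

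\emph{Step 3: $t$ acts as $\phi_x$ up to nilpotents.}
Let $y$ be a point of $\Lambda[t]$ over $\supp K$. At $y$ we have $g=u\circ(\phi-t)$. If $\phi-t$ is invertible, then $\cone(g)\cong V$ at $y$, and the $\Lambda[t]$-module $W$ is zero there. Otherwise $\phi-t$ is nilpotent, and $g$ is $\otimes$-nilpotent at $y$. By Lemma~\ref{lem:basic}(v), we have $g^{\otimes j}\otimes_{\Lambda[t]}W=0$ for some $j$.

Now restrict to $\Lambda$ and apply $h_x$ for $x\in\supp K$. As $u^{\otimes j}\otimes W$ is a monomorphism at $x$, we find that $(\phi_x-t)^j=0$ on $h_x(W)$. Hence $t\otimes1-1\otimes t$ is nilpotent at every point, so $(W,t)$ is a function. A point $x\in\supp W$ lies in $D(t)$ exactly when $\phi_x$ is invertible.

\emph{Step 4: the support of $W$.}
Let $x\in\supp K$ and put $E=E_x$. The composite of $f_0$ with $C_0\to\cone(u_0)$ is zero at $x$, so $f_0\otimes E=(u_0\otimes E)\circ\theta$ for some $\theta\colon\Sigma^{d_0}E\to E$. Make $E$ into a $\Lambda[t_0]$-module by letting $t_0$ act as $\theta$.

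Let $\zeta$ be either $f_0-t_0u_0$, or the base change of a map of perfect $\Lambda$-modules which is zero at $x$. Then $\zeta\otimes_{\Lambda[t_0]}E$ is null as a map of $\Lambda$-modules. Every $\Lambda[t_0]$-module $Y$ is the cone of a map $\Sigma^{d_0}Y[t_0]\to Y[t_0]$, so a composite of two maps which are null over $\Lambda$ is null over $\Lambda[t_0]$. Therefore $E$ kills $\zeta^{\otimes2}$. By Proposition~\ref{prop:points}(v), there is a point $y_0$ of $\Lambda[t_0]$ at which all of these squares are zero. It lies over $x$ by Lemma~\ref{lem:basic}(iii), and $(\phi_0-t_0)^2=0$ at $y_0$.

It follows that $\phi_0^q=t_0^q$ at $y_0$. In case (a) this is by Proposition~\ref{prop:simple}, and otherwise it is by the binomial theorem. Let $y$ be the point of $\Lambda[t]$ obtained from $y_0$ along $t\mapsto t_0^q$. Then $g$ is zero at $y$, so $\cone(g)$ has rank $(a+1|b+1)$ and $W$ is non-zero at $y$. Since $W$ is the cone of a self-map of $W[t]$, its underlying $\Lambda$-module is non-zero at $x$. This proves the theorem in cases (a) and (b), and for $\F_p$-algebras.

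\emph{Step 5: case (c).}
Put $\Lambda'=\Lambda\otimes\F_p$. We lift the construction from $\Lambda'$ to $\Lambda$. Define $\Lambda[s,t]=\Lambda[s]\otimes R$ with $R$ as in Lemma~\ref{lem:polynomial}, and form the graded left module $\cN$ as before. Its $n$th tensor power over $\Lambda[s]$ is an $R^{\otimes n}$-module, and extension along $\mu_n$ gives a perfect graded $\Lambda[s,t]$-module $\cN^{(n)}$. Permuting the factors and using a homotopy $\mu_n\sigma\simeq\mu_n$ gives an automorphism $\widetilde\sigma$ of $\cN^{(n)}$ for each $\sigma\in\Sigma_n$.

The space of graded $E_1$-$\F_p$-algebra maps $\F_p[t]^{\otimes n}\to\F_p[t]$ is discrete, since in weight $j$ both sides are concentrated in degree $dj$. Hence $\cN^{(n)}\otimes\F_p$ is the $n$th tensor power of $\cN$ over $\Lambda'[s,t]$, and $\widetilde\sigma$ becomes the usual action of $\sigma$.

Let $B$ be the $\Lambda$-algebra of weight-preserving endomorphisms of $\cN^{(n)}$. Its formation commutes with base change because $\cN^{(n)}$ is perfect, and we have shown that the image of $\pi_0B\to\pi_0(B\otimes\F_p)$ contains $e$. As $\Lambda\to\Lambda'$ is a cover, the kernel is nil by Lemma~\ref{lem:basic}(i) and (iv). Therefore $e$ lifts to an idempotent $\widetilde e$, and we put $\cW=K\otimes\widetilde e\,\cN^{(n)}$.

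The large weights of $\cW/s$ are perfect and vanish over $\Lambda'$, so they are zero. As in Step 2 we obtain a perfect $\Lambda$-module $W$ with a self-map $t$, which becomes the required function over $\Lambda'$. All of the conclusions can be checked at points, and hence on a cover.
\end{proof}

\section{Points of finite height}\label{sec:finite}
In this section we apply Theorem~\ref{thm:realize} one cell at a time. This is possible at finite height because the unit is simple there.

\begin{prop}\label{prop:finite}
Let $A$ be a commutative ring spectrum and $A\to\Lambda$ a ring map. Suppose that $\Lambda$ satisfies Hypothesis~\ref{hyp:ring}(a) or (b), and that all of its points have finite height. Let $x$ be generic in a closed set $Z\subseteq X(\Lambda)$, and let $N$ be a perfect $A$-module which is zero at $x$. Then there is a function $v$ on $Z$ such that $x\in D(v)$ and $N$ is zero at all points of $D(v)$.
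\end{prop}
\begin{proof}
Say that a property holds \emph{near $x$} if it holds at all points of $D(v)$, for some function $v$ on $Z$ with $x\in D(v)$. Finitely many such properties hold simultaneously near $x$. We prove the following for finite cell $A$-modules $C$ by induction on the number of cells, where ranks are taken at the underlying points of $A$:
\begin{enumerate}
\item for some $a$ and $b$, the module $C$ has rank $(a|b)$ near $x$;
\item each map of $A$-modules $f\colon\Sigma^d\one\to C$ is zero near $x$, or is non-zero near $x$.
\end{enumerate}
By Proposition~\ref{prop:simple}, such a map $f$ is a monomorphism wherever it is non-zero.

For (1), apply the inductive hypothesis to the attaching map of the last cell and to its target. Near $x$, either this map is zero and the cell adds a composition factor, or it is a monomorphism and the cell removes one. The parity of this factor is determined by the cell, except at points where $\one$ is isomorphic to an odd suspension of itself. At those points only $a+b$ matters. This proves (1).

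For (2), suspend so that the first cell is a map $u\colon\one\to C$, and put $V=\cone(u)$. The inductive hypothesis applies to $V$, to the composite $\Sigma^d\one\to C\to V$, and to the dual of $V\to\Sigma\one$. If the composite is non-zero near $x$, then so is $f$. Otherwise $f$ lands in the image of $u$ near $x$. If in addition $V\to\Sigma\one$ is non-zero near $x$, then $u$ is zero near $x$, and so is $f$.

In the remaining case there is a function $(W,v)$ on $Z$ with $x\in D(v)$, such that $u$ and $f$ satisfy the hypotheses of Theorem~\ref{thm:realize} on $D(v)$. Apply that theorem over $L_{W/v}\Lambda$ with $K=W$, and then Lemma~\ref{lem:denominators}. This gives a function $(W',v')$ with $\supp W'=\supp W$, such that $D(v')$ is the set of points of $D(v)$ at which $f$ is non-zero. If $x\in D(v')$, then $f$ is non-zero near $x$. If not, then $v'$ vanishes on $Z$ since $x$ is generic. In that case $(W\otimes W'/v',v\otimes1)$ is a function on $Z$, and it shows that $f$ is zero near $x$.

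Finally, replace $N$ by $N\oplus\Sigma N$ and apply (2) to the coevaluation $\one\to N\otimes N^*$.
\end{proof}

\begin{cor}\label{cor:finite}
Let $A$ be a commutative ring spectrum and let $A\to\Lambda$ be a map to a primary ring in which $p$ is nilpotent. Suppose that $\Lambda$ has a point of finite height. If a perfect $A$-module $N$ is zero at one point of $\Lambda$, then $\Lambda\otimes_AN=0$.
\end{cor}
\begin{proof}
Let $n\geq1$ be the least height of a point of $\Lambda$. By~\cite{HS}, a finite $p$-local spectrum of type $n$ has a balanced $v_n$-self-map. Its base change is a function on $X(\Lambda)$ which is invertible exactly at the points of height $n$. By Lemma~\ref{lem:transfer}, some element of $\pi_*\Lambda$ of positive degree has the same property. This element is not nilpotent, so it is a unit and all points have height $n$. By Corollary~\ref{cor:constant}, every point is generic in $X(\Lambda)$ and the function given by Proposition~\ref{prop:finite} vanishes nowhere.
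\end{proof}

\section{Points of infinite height}\label{sec:infinite}
In this section we prove the analogue of Corollary~\ref{cor:finite} when all points have infinite height. The unit of $\cA_x$ need no longer be simple, so we change the ring instead. We show that one can kill an element, or adjoin one, by a cover which is again primary.

Write $k=\F_p$, and let $\Sym(\Sigma^dk)$ be the free commutative $k$-algebra on a class of degree $d\in\Z$. Let $S$ be such an algebra or the $p$-local sphere. The unique point of $k$ gives a point $x_S$ of $S$ along the augmentation $S\to k$. A map of perfect $S$-modules is zero at $x_S$ exactly when it is killed by $k\otimes_S-$.

\begin{lem}\label{lem:origin}
Let $S=\Sym(\Sigma^dk)$, graded by giving the generator weight $1$. If $x$ is a point of $S$ at which all homogeneous elements of positive weight are nilpotent, then $x=x_S$.
\end{lem}
\begin{proof}
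We work with graded $S$-modules $Y$ which are bounded below in weight, and write $H(Y)=\pi_*(k\otimes_SY)$. Such a module has a minimal cell structure, with cells indexed by a basis of $H(Y)$. In particular $H$ detects equivalences.

The algebra $H(k)=\pi_*\Sym(\Sigma^{d+1}k)$ is free graded-commutative (polynomial if $p=2$) on certain iterated Dyer-Lashof operations applied to the fundamental class. The iterated $p$th powers of the polynomial generators are also of this form. The suspension $\sigma$, from the positive weight part of $\pi_*S$ to $H(k)$, commutes with the operations up to sign. For these facts see~\cite[Chapters III and IX]{BMMS}. Hence there are elements $y_1,y_2,\ldots\in\pi_*S$ of positive weight such that the monomials $\prod_i(\sigma y_i)^{a_i}$ with $0\leq a_i\leq n_i$ form a basis of $H(k)$. Here $n_i=p-1$ if $y_i$ has odd degree, and $n_i=1$ otherwise.

Let $J_i=\Sym^{n_i}(S/y_i)$, which is a summand of $(S/y_i)^{\otimes n_i}$ as $n_i<p$. The augmentation extends over $S/y_i$, and multiplication gives a map $J_i\to k$. It identifies $H(J_i)$ with the span of $1,\sigma y_i,\ldots,(\sigma y_i)^{n_i}$. Therefore
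\[\bigotimes_{i\geq1}J_i\simeq k.\]

We claim that each $J_i$ is non-zero at $x$. If $n_i=1$, this holds since $y_i$ is nilpotent at $x$. Otherwise put $C=S/y_i$ and let $P$ be its top cell, which has even degree. There are cofibre sequences
\[\one\to\Sym^{p-1}C\to\Sym^{p-2}C\otimes P\qquad\text{and}\qquad\Sym^{p-2}C\to\Sym^{p-1}C\to P^{\otimes(p-1)},\]
given by projecting one factor to $P$ and by multiplying with the bottom cell respectively. One verifies this by applying $H$. The two connecting maps compose to a map $P^{\otimes p}\to\Sigma^2\one$, which is an element of $\pi_*S$ of positive weight. If $J_i$ were zero at $x$, this element would be invertible at $x$. This proves the claim.

Suppose now that $k$ is zero at $x$. Then the unit of some finite subcomplex of $k$ is zero at $x$. Its fibre is a map $\xi\colon Y\to\one$ which is an epimorphism at $x$ and satisfies $\xi\otimes k=0$.

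Define the \emph{size} of a class of degree $i$ and weight $w$ to be $i+(1-d)w$. All classes in $\pi_*S$ and $H(k)$ have non-negative size, and $H(k)$ is finite dimensional in each size. Let $D$ bound the sizes of the cells of $Y$, and choose $j$ so that $\sigma y_i$ has size at least $D+2$ for $i>j$. Put $J=\bigotimes_{i\leq j}J_i$, and let $I$ be the fibre of $\one\to\bigotimes_{i>j}J_i$. The cells of $I$ have size at least $D+1$, and there are cofibre sequences
\[J\otimes I^{\otimes(n+1)}\to J\otimes I^{\otimes n}\to k\otimes I^{\otimes n}.\]
Since $\xi\otimes k=0$, the map $\xi^{\otimes n}\otimes J$ factors through $J\otimes I^{\otimes n}$, whose homotopy lies in sizes at least $n(D+1)$. The cells of $Y^{\otimes n}\otimes J$ have size at most $nD$ plus a constant. Hence $\xi^{\otimes n}\otimes J=0$ for large $n$. This is impossible, as $\xi$ is an epimorphism and $J$ is non-zero at $x$. So $k$ is non-zero at $x$, and $x=x_S$ by Proposition~\ref{prop:points}(vi).
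\end{proof}

\begin{lem}\label{lem:kill}
Let $S$ be $\Sym(\Sigma^dk)$ or the $p$-local sphere. Let $\Lambda$ be a primary $E_m$-$S$-algebra in which $p$ is nilpotent, and suppose that all of its points lie over $x_S$. Then $\Lambda'=\Lambda\otimes_Sk$ is non-zero, and $\Lambda\to\Lambda'_\eta$ is a cover for every minimal homogeneous prime $\eta$ of $\pi_*\Lambda'$.
\end{lem}
\begin{proof}
Write $k=\colim_jC_j$ using a minimal cell structure over $S$, with $C_j$ finite and $C_0=S$. The attaching maps are zero at $x_S$. So at every point of $\Lambda$, the maps $\one\to C_j\to k$ are monomorphisms, and the cone of the first has a rank which does not depend on the point. In particular $\Lambda\to\Lambda'$ is a cover. Hypothesis~\ref{hyp:ring}(c) follows if $S$ is the sphere, and otherwise it holds because $\Lambda$ is a $k$-algebra.

The ring $H=\pi_*(k\otimes_Sk)$ is a commutative Hopf algebra over $k$, which is connected with respect to the weight or the degree. The coaction is a map $\Lambda'\to\Lambda'\otimes_kH$ of ring objects in $\Lambda$-modules. Hence $Q=\pi_*\Lambda'$ and $Q_x=\Hom_*(\one,h_x\Lambda')$ are $H$-comodule algebras, and $Q\to Q_x$ respects the coaction.

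We first show that a primitive element $f\in Q$ which is nilpotent in one $Q_x$ is nilpotent. Being primitive means that $f\otimes1=1\otimes f$ in $\pi_*(\Lambda'\otimes_\Lambda\Lambda')$. At any point, the cokernel $F$ of $\one\to\Lambda'$ is flat, so $F\to F\otimes\Lambda'$ is a monomorphism. It follows that $f$ factors through the unit at every point. Lift $f$ to $\Lambda\otimes_SC_j$ for some $j$. This lift and the unit satisfy the hypotheses of Theorem~\ref{thm:realize} with $K=\one$. By Corollary~\ref{cor:constant}, the resulting scalars are nilpotent at all points or at none. In our situation they are nilpotent at all points, so $f$ is nilpotent by Lemma~\ref{lem:basic}(iv).

Since $k$ is perfect, tensor products of reduced $k$-algebras are reduced. Thus $H_{\mathrm{red}}$ is a connected Hopf algebra, and $Q_{\mathrm{red}}\to(Q_x)_{\mathrm{red}}$ is a map of $H_{\mathrm{red}}$-comodules. If its kernel were non-zero, it would contain a non-zero homogeneous primitive. A lift $f\in Q$ is primitive modulo nilpotents, so $f^{p^j}$ is primitive for large $j$. This element is nilpotent in $Q_x$ but not in $Q$, contradicting the previous paragraph.

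Hence no homogeneous element outside $\eta$ is nilpotent in $Q_x$, and $\Lambda'_\eta$ is non-zero at every $x$.
\end{proof}

\begin{lem}\label{lem:adjoin}
Let $\Lambda$ be a primary $E_m$-$k$-algebra with $m\geq6$ and with a unit of degree $2$. Let $y$ be a point of $\Lambda'=\Lambda\otimes_k\Sym(\Sigma^dk)$. There is a primary $E_{m-2}$-$\Lambda'$-algebra $\Lambda''$ which is non-zero at $y$, such that $\Lambda\to\Lambda''$ is a cover.
\end{lem}
\begin{proof}
The ring $\pi_*\Lambda'$ is free and integral over a polynomial ring $\pi_*\Lambda[z_1,z_2,\ldots]$, where the $z_i$ are the squares of the polynomial generators, moved to degree $0$ using the unit. The elements of $\pi_0\Lambda[z_1,z_2,\ldots]$ which are nilpotent at $y$ form a prime ideal. Choose a subset $T$ of the $z_i$ which is a transcendence basis for its residue field over the residue field $\kappa$ of $\pi_0\Lambda$.

Invert the polynomials in $\pi_0\Lambda[T]$ with non-zero image in $\kappa[T]$. These are invertible at $y$. The result is a local ring $O$, flat over $\pi_0\Lambda$, whose maximal ideal is nil. For each $z_i\notin T$, choose a monic polynomial $f_i\in O[z_i]$ which is nilpotent at $y$. By Theorem~\ref{thm:burklund}, the cone of a power of $f_i$ is an $E_{m-2}$-algebra over this localization of $\Lambda'$. The module category is $E_{m-1}$-monoidal, so the tensor product of all of these cones is again an $E_{m-2}$-algebra. It is non-zero at $y$ by Lemma~\ref{lem:basic}(i), so it has a point $y'$ over $y$.

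Its homotopy is free and integral over $\pi_*\Lambda\otimes_{\pi_0\Lambda}O$. It is therefore flat over $\pi_*\Lambda$, and all of its homogeneous primes are minimal. Let $\Lambda''$ be its localization at the prime of elements which are nilpotent at $y'$. This is primary, and a flat map of primary graded rings is faithfully flat.
\end{proof}

We now alternate the two constructions. Let $k[\beta^{\pm1}]$ be the commutative $k$-algebra given by the graded Laurent polynomial ring with $|\beta|=2$.

\begin{prop}\label{prop:null}
Let $B\to L$ be a map of commutative $k[\beta^{\pm1}]$-algebras, and let $\Lambda$ be a primary $E_m$-$B$-algebra with $\Lambda\otimes_BL\neq0$. Let $\xi\colon Y\to B$ be a map of $B$-modules which becomes null over $L$, where $Y$ has $r$ cells. If $m\geq2r+4$, then $\xi$ becomes null over some cover of $\Lambda$.
\end{prop}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $g\in\pi_dB$ be the restriction of $\xi$ to the first cell, and let $Y'$ be the quotient of $Y$ by this cell. The element $g$ defines a map $S=\Sym(\Sigma^dk)\to B$, and the composite $S\to L$ factors through $k$. So elements of positive weight become zero in the non-zero ring $\Lambda\otimes_BL$, and hence are nilpotent in $\Lambda$. By Lemma~\ref{lem:origin}, all points of $\Lambda$ lie over $x_S$.

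Put $B_1=B\otimes_Sk$ and $L_1=L\otimes_Sk$. Lemma~\ref{lem:kill} gives a primary $E_m$-$B_1$-algebra $\Lambda_1$ which covers $\Lambda$. Since it is a cover, the ring $\Lambda_1\otimes_{B_1}L_1=\Lambda_1\otimes_\Lambda(\Lambda\otimes_BL)$ is non-zero. Over $B_1$ the element $g$ is zero, so $\xi$ factors through a map $\xi_1\colon Y'\to\one$. Over $L_1$ the restriction of $\xi_1$ to $Y$ is null. Hence $\xi_1=c\circ\partial$ over $L_1$, where $\partial\colon Y'\to\Sigma^{d+1}\one$ is the connecting map and $c\in\pi_{d+1}L_1$.

Let $B_2=B_1\otimes_k\Sym(\Sigma^{d+1}k)$, and map it to $L_1$ by sending the generator $\widetilde c$ to $c$. Over $B_2$, the map $\xi$ factors through $\xi_2=\xi_1-\widetilde c\circ\partial$, and $\xi_2$ becomes null over $L_1$. Choose a point of $\Lambda_1\otimes_{B_1}L_1$, and let $y$ be the underlying point of $\Lambda'=\Lambda_1\otimes_{B_1}B_2$. Lemma~\ref{lem:adjoin} gives a primary $E_{m-2}$-$\Lambda'$-algebra $\Lambda_2$ which covers $\Lambda_1$ and is non-zero at $y$. It is an $E_{m-2}$-$B_2$-algebra, and
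\[\Lambda_2\otimes_{B_2}L_1=\Lambda_2\otimes_{\Lambda'}(\Lambda_1\otimes_{B_1}L_1)\]
is non-zero at $y$ by Lemma~\ref{lem:basic}(i). Now apply the inductive hypothesis to $B_2\to L_1$, $\Lambda_2$ and $\xi_2$.
\end{proof}

\begin{thm}\label{thm:primary}
Let $A$ be a commutative ring spectrum and $N$ an $A$-module with $c$ cells. Let $\Lambda$ be a primary $E_m$-$A$-algebra in which $p$ is nilpotent, where $m\geq2c^2+4$. If $N$ is zero at one point of $\Lambda$, then $\Lambda\otimes_AN=0$.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:finite} we may assume that all points of $\Lambda$ have infinite height. Lemma~\ref{lem:kill} for the $p$-local sphere then gives a primary cover which is an $E_m$-algebra over $A\otimes k$. Adjoining $\beta^{\pm1}$ and localizing at a minimal prime is faithfully flat on homotopy. So we may assume that $\Lambda$ is an algebra over $B=A\otimes k[\beta^{\pm1}]$.

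Put $L=L_NB$. As $N$ is zero at some point of $\Lambda$, we have $\Lambda\otimes_BL\neq0$. The evaluation $N^*\otimes N\to\one$ becomes null over $L$, and its source has $c^2$ cells. By Proposition~\ref{prop:null} it becomes null over a cover of $\Lambda$. Hence $N$ becomes zero over this cover, and so over $\Lambda$.
\end{proof}

\section{The periodicity theorem}\label{sec:main}
In this section we assemble the proofs of the main theorems. Fix a commutative ring spectrum $A$ and a perfect $A$-module $N$. We begin at a generic point.

\begin{prop}\label{prop:generic}
Let $x$ be generic in a closed set $Z\subseteq X(A)$, and suppose that $x\notin\supp N$. There is a function $v$ on $Z$ such that $x\in D(v)$ and $D(v)\cap Z\cap\supp N=\emptyset$.
\end{prop}
\begin{proof}
Suppose first that $x$ has characteristic $p$. Let $Z^\circ$ be the intersection of $Z$ with the sets $D(v)$, for all functions $v$ on $Z$ with $x\in D(v)$. By compactness it suffices to show that $Z^\circ\cap\supp N=\emptyset$. We may assume that $N$ has $c$ cells, and we put $m=2c^2+4$. By Theorem~\ref{thm:primary}, it is enough to find a primary $E_m$-$A$-algebra in which $p$ is nilpotent and which is non-zero at all points of $Z^\circ$.

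For each perfect $K$ with $Z\subseteq\supp K$, apply Theorem~\ref{thm:burklund} to the fibre of $\one\to K\otimes K^*$. This gives a perfect $E_m$-$A$-algebra with the same support as $K$. For a finite tensor product $P$ of these algebras, put
\[P^\sharp=P\times_{P\otimes P}P.\]
This is a perfect $E_m$-$A$-algebra with the same support as $P$.

We claim that multiplication by an element $f\in\pi_*P^\sharp$ of even degree is a function on $Z$. The projections $f_1,f_2\in\pi_*P$ satisfy $f_1\otimes1=1\otimes f_2$, and multiplying gives $f_1=f_2$. So $f\otimes1-1\otimes f$ is killed by all four projections $P^\sharp\otimes P^\sharp\to P\otimes P$. An element of a pullback of rings which is killed by both projections has square zero. Using this twice shows that $f\otimes1-1\otimes f$ is nilpotent, as claimed.

Let $\Lambda$ be the filtered colimit of the $P^\sharp$. It is non-zero exactly at the points of $Z$. If an element of even degree vanishes at $x$, then it vanishes on $Z$ since $x$ is generic, and so it is nilpotent in $\Lambda$. This applies in particular to $p$. All other elements of even degree are invertible at the points of $Z^\circ$, and inverting them gives the required primary algebra.

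Now suppose that $x$ has characteristic zero, and let $Z_\Q$ be the preimage of $Z$ in $X(A\otimes\Q)$. Let $(W',t)$ be a function on $Z_\Q$. After adding a suspended copy and multiplying $t$ by a positive integer, it is extended from a function $(W_0,v_0)$ over $A$. The points of $Z\setminus\supp W_0$ have positive characteristic, so by compactness they lie in $\supp A/n$ for some $n\geq1$. Then $(W_0\oplus A/n,nv_0\oplus0)$ is a function on $Z$ which vanishes at the same points of $Z_\Q$ as $t$.

It follows that a point over $x$ is generic in $Z_\Q$. Apply Proposition~\ref{prop:finite} to $A\otimes\Q$, and lift the resulting function in this way. We obtain a function $v$ on $Z$ with $x\in D(v)$, such that all points of $D(v)\cap Z\cap\supp N$ have positive characteristic. By compactness, a positive integer multiple of $v$ is as required.
\end{proof}

For a function $(W,v)$ on a closed set $Z$, write $D_Z(v)=Z\cap D(v)$, and write $V_Z(v)$ for the closed set $Z\cap\supp W/v$. A \emph{stratum of $Z$ of length $0$} is a set $D_Z(v)$. A \emph{stratum of $Z$ of length $l+1$} is a stratum of length $l$ of some $V_Z(v)$. The intersection of a stratum with a closed subset $Z'\subseteq Z$ is a stratum of $Z'$ of the same length.

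\begin{lem}\label{lem:strata}
For every closed set $Z$, the set $Z\setminus\supp N$ is a finite union of strata of $Z$.
\end{lem}
\begin{proof}
By compactness it suffices to show that each $x\in Z\setminus\supp N$ lies in a stratum which misses $\supp N$. Consider the closed sets containing $x$ which are obtained from $Z$ by finitely many operations $Z'\mapsto V_{Z'}(v)$. They are closed under finite intersections, and we let $Z_\infty$ be the intersection of all of them. By compactness, a function on $Z_\infty$ is a function on one of these sets. If it vanishes at $x$, it therefore vanishes on $Z_\infty$, so $x$ is generic in $Z_\infty$.

Let $v$ be the function given by Proposition~\ref{prop:generic}. By compactness again, one of our sets $Z'$ is such that $v$ is a function on $Z'$ and $D_{Z'}(v)$ misses $\supp N$. This is the required stratum.
\end{proof}

\begin{thm}\label{thm:dense}
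Let $Z\subseteq X(A)$ be a closed set which is not contained in $\supp N$. There is a function $v$ on $Z$ such that $D_Z(v)$ is non-empty and misses $\supp N$.
\end{thm}
\begin{proof}
Write $U=Z\setminus\supp N$ as a finite union of strata. We prove that if $(G,g)$ is a function on $Z$ and $O=U\cap D(g)$ is non-empty, then there is a function $v$ on $Z$ with $\emptyset\neq D_Z(v)\subseteq O$. The theorem is the case where $g$ is the identity of $\one$. We use induction on the sum of $l+1$ over the chosen strata which meet $O$, where $l$ is the length, allowing $Z$ and $g$ to vary.

Let $C$ be one of the strata which meet $O$. If it has length $0$, then $C=D_Z(f)$ and we take $v=f\otimes g$. Otherwise $C$ is a stratum of smaller length of some $Z'=V_Z(f)$. If $D(f)$ meets $O$, replace $g$ by $f\otimes g$. The new set $O$ misses $C$, so the inductive hypothesis applies.

It remains to treat the case $O\subseteq Z'$. The inductive hypothesis for $Z'$ gives a function $(W',v')$ on $Z'$ with $\emptyset\neq D_{Z'}(v')\subseteq O$, and we extend it by zero. Put $K=N\oplus G/g$, so that $Z\setminus O=Z\cap\supp K$. The set $D(v')\cap\supp K$ misses $Z'$. By compactness we may tensor $W'$ with a perfect module whose support contains $Z'$, and so assume that $D(v')\cap\supp K=\emptyset$. Checking at points shows that $(W'\oplus K,v'\oplus0)$ is a function. Its support contains $Z'\cup(Z\setminus O)=Z$, and $D_Z(v'\oplus0)=D_{Z'}(v')$.
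\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Theorem~\ref{thm:dense} to $Z=\supp M$, and tensor the resulting function with $M$. This gives a function $(W,v)$ with $\supp W=\supp M$, such that $D(v)$ is non-empty and misses $\supp N$. Thus $v$ is not nilpotent, while $v\otimes N$ is nilpotent at every point and hence nilpotent. Replace $v$ by a power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that (ii) holds. The modules $Y$ for which $v\otimes Y$ is nilpotent form a thick subcategory containing $N$. It does not contain $M$, since $v$ is not nilpotent. This proves (i).

Suppose that (i) holds. The module $M$ is the sum of its $p$-primary parts, and one of them, say $M_p$, does not lie in $\thick(N)$. By Theorem~\ref{thm:C} and Lemma~\ref{lem:transfer}, $M_p$ has a balanced self-map $w$ such that $D(w)$ is non-empty and misses $\supp N$. A power of $w$ is killed by $N$. Its extension by zero to $M$ is still balanced, since distinct primary parts have zero tensor product.
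\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $N$ be torsion and let $x\in\supp N$. Then $x$ has some characteristic $p>0$. Generalized Moore modules are closed under tensor products. Let $Z$ be the intersection of the supports of those which are non-zero at $x$, and note that $A/p$ is one of them.

Suppose that $Z$ is not contained in $\supp N$, and let $(W,v)$ be given by Theorem~\ref{thm:dense}. By compactness there is a generalized Moore module $K$, killed by a power of $p$, with $x\in\supp K\subseteq\supp W$. Lemma~\ref{lem:transfer} gives a balanced self-map $w$ of $K$ with $D_Z(w)=D_Z(v)$. The support of the generalized Moore module $K/w$ then contains $x$ but does not contain $Z$, which is a contradiction.

Hence $Z\subseteq\supp N$, and by compactness some generalized Moore module $K$ satisfies $x\in\supp K\subseteq\supp N$. Finitely many of these supports cover $\supp N$, and the corresponding modules generate $\thick(N)$.
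\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Part (i) is Theorem~\ref{thm:A} for $M=A$, since the square of a homogeneous element is a balanced self-map of $A$. For (ii), a perfect algebra $B$ is descendable exactly when $A\in\thick(B)$. An element of $\pi_*A$ annihilates the identity of $B$ exactly when it maps to zero in $\pi_*B$.
\end{proof}

\section{A rational example}\label{sec:rational}
In this section we show that the torsion hypothesis in Theorem~\ref{thm:A} is needed. By~\cite[1.2, 1.3]{Williamson}, every commutative rational DGA corresponds to a commutative $H\Q$-algebra with the same symmetric monoidal homotopy category of modules. We may therefore work in algebra.

\begin{eg}\label{eg:rational}
Consider the commutative DGA
\[A=\Q[a,t,y]/(a^2,y^2),\qquad|a|=|t|=0,\quad|y|=-1,\qquad da=dy=0,\quad dt=ay.\]
We have $H_0A=\Q\oplus a\Q[t]$, and the only other homology is in degree $-1$. Thus every homogeneous element of $H_*A$ is nilpotent or invertible.

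Let $B$ be obtained from $A$ by adjoining exterior generators $e$ and $e'$ of degree $1$, with $de=a$ and $de'=t+ye$. This is a commutative DGA, and it is an $A$-module with four cells. It is non-zero, since it maps to $\Q$ by sending all five generators to zero. On the other hand, it becomes zero along the map $A\to\Q$ which sends $t$ to $1$ and sends $a$ and $y$ to zero. Hence $A\notin\thick(B)$.

A self-map $v$ of $A$ with $v\otimes_AB=0$ is not invertible, so it is nilpotent. Therefore the conclusion of Theorem~\ref{thm:A} fails for $M=A$ and $N=B$. Likewise $B$ is not descendable, although the kernel of $H_*A\to H_*B$ is nil.
\end{eg}

In this example $t$ defines a scalar at every point, but no non-constant polynomial in $t$ is a cycle. Over $\F_p$ the same formulas make $t^p$ a cycle, and a power of it is the self-map promised by Theorem~\ref{thm:A}.

\end{document}
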